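\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\noindent\textbf{The Saloff-Coste problem on compact connected groups\\ and nonnegatively curved manifolds}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\textbf{Abstract}

\medskip
\noindent By a theorem of Bendikov and Berg, the convolution square of an absolutely continuous Gaussian product distribution on the infinite-dimensional torus has a continuous density. We consider an arbitrary Gaussian distribution on a compact connected Abelian group and assume only that it is not singular. We prove that its convolution power of order $s$ has a square integrable density for $s>2$ and a continuous density for $s>4$. The underlying estimate does not depend on the dimension, and it answers a question of Saloff-Coste: the mixing times of Brownian motion on a flat torus in total variation, in $L^2$ and in the uniform norm agree up to an absolute constant. The same is true on every compact manifold of nonnegative Ricci curvature, and for this class the constants $2$ and $4$ are sharp. The proofs test a Gaussian distribution against densities whose Fourier transforms have finite support.

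\medskip
\noindent\textbf{Keywords} Compact connected Abelian group $\cdot$ Gaussian distribution $\cdot$ Haar distribution $\cdot$ Mixing time $\cdot$ Ricci curvature

\medskip
\noindent\textbf{Mathematics Subject Classification} Primary 60B15 Secondary 58J65 $\cdot$ 43A25 $\cdot$ 11H06

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold, let $m$ be its normalized volume, and let $p_t(x,z)$ be the kernel of $e^{t\Delta}$ with respect to $m$. The time that Brownian motion on $M$ needs to approach equilibrium is measured by the numbers
\begin{equation}\label{T}
T_r=\inf\Big\{t>0:\ \sup_{x\in M}\|p_t(x,\cdot)-1\|_{L^r(m)}\le \tfrac12\Big\},\qquad r=1,2,\infty .
\end{equation}
The supremum here is continuous and nonincreasing in $t$, and $T_1\le T_2\le T_\infty\le 2T_2$. The number $T_1$ is the mixing time in total variation. The other two can be computed from the spectral decomposition of $\Delta$, but a priori they could be much larger than $T_1$.

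For products of circles the situation is well understood. In infinite dimension it is described by a theorem of A.~Bendikov and C.~Berg (see \cite{Berg,Ben}).

\begin{thmA}
Let $a_k>0$, and let $\gamma_t$ be the Gaussian distribution on the torus $\mathbb T^\infty$ with the characteristic function $\exp\{-t\sum_k a_ky_k^2\}$. Then $\gamma_t$ is absolutely continuous if and only if $\sum_k e^{-2a_kt}<\infty$, and $\gamma_t$ has a continuous density if and only if $\sum_k e^{-a_kt}<\infty$.
\end{thmA}

Thus $\gamma_{2t}$ has a continuous density as soon as $\gamma_t$ is absolutely continuous. The proof relies on Kakutani's theorem on product measures and does not apply to non-diagonal quadratic forms.

In connection with his work with Bendikov on Gaussian semigroups on compact groups (see e.g.\ \cite{BS}), L.~Saloff-Coste \cite{SC} asked whether $T_1$ and $T_2$ are comparable with a constant independent of the dimension. The infinite-dimensional counterpart of this question is whether a Gaussian semigroup consisting of absolutely continuous distributions must have continuous densities. The case of flat tori $\mathbb R^n/L$ was taken up by Dadush and Regev \cite{DR}, who related it to Dadush's reverse Minkowski conjecture. The proof of that conjecture by Regev and Stephens-Davidowitz \cite{RS} yields $T_2\le C(\log n)^2\,T_1$ for $n\ge2$. This is the best earlier bound known to us. Under nonnegative curvature, Salez \cite{Sa} found a dimension-free way to pass from total variation to relative entropy. A bound on the entropy, however, does not bound the $L^2$ norm.

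We answer the question in the affirmative for all compact manifolds of nonnegative Ricci curvature. These include flat tori and compact Lie groups with bi-invariant metrics. If $\lambda_1$ is the spectral gap, then
\begin{equation}\label{main}
T_2\le 2T_1+K\sqrt{T_1/\lambda_1},\qquad T_\infty\le 4T_1+2K\sqrt{T_1/\lambda_1}\le K_1T_1,
\end{equation}
where $K$ and $K_1$ are absolute constants. In \S2 we prove the basic estimate on compact connected Abelian groups and settle the infinite-dimensional question for them. In \S3 we extend the estimate to manifolds, deduce (\ref{main}), and treat central Gaussian semigroups on non-Abelian groups. In \S4 we show that the constants $2$ and $4$ in (\ref{main}) are sharp. We also show that for Abelian groups the constant $4$ cannot be replaced by a number less than $e$. Its exact value for that class remains undetermined.

Our method bears some resemblance to that of Feldman's article \cite{F} on the Heyde theorem. There a problem about distributions on a compact group is moved to the discrete character group and decided on finite parts of it. Positive results come from an exhaustion of the character group. On connected groups a decisive part is played by distributions whose characteristic functions have finite support, such as the one with the density $1+\mathrm{Re}\,(x,y_0)=\frac12|1+(x,y_0)|^2$ (see \cite[Theorem 4.1]{F}). In \cite{F} such a density is a counterexample. We use densities of this kind as tests which distinguish a Gaussian distribution from the Haar distribution. Each test is built from a large finite set of characters. The resulting density is then smoothed by solving an equation on the character group, which does not enlarge the support of its Fourier transform. The main ingredient is the pointwise inequality (\ref{key}) for the solution. Its proof uses the commutation of the gradient with the semigroup, a basic tool of the Bakry--\'Emery theory \cite{BGL}.

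All groups below are second countable. For a compact connected Abelian group $X$ we write $Y$ for its character group, which is discrete and torsion-free. We write $(x,y)$ for the value of $y\in Y$ at $x\in X$, and $A(X,H)$ for the annihilator of a subgroup $H$ of $Y$. The Haar distribution is denoted by $m$. Densities, singularity and the norms $\|\cdot\|_r$ always refer to $m$. Let $\varphi$ be a nonnegative function on $Y$ such that
\begin{equation}\label{par}
\varphi(u+v)+\varphi(u-v)=2\varphi(u)+2\varphi(v),\qquad u,v\in Y.
\end{equation}
The \emph{Gaussian semigroup} corresponding to $\varphi$ consists of the distributions $\gamma_t$, $t>0$, with the characteristic functions $\hat\gamma_t(y)=e^{-t\varphi(y)}$. Every Gaussian distribution on $X$ is a shift of a member of such a semigroup \cite[Chapter IV]{Pa}. Put
$$N(\lambda)=\mathrm{card}\,\{y\in Y:\ \varphi(y)\le\lambda\}.$$

For a distribution $\mu$ let $\mu\wedge m$ be the largest measure dominated by both $\mu$ and $m$, and let $\delta(\mu)$ be its total mass. Then $1-\delta(\mu)$ is the total variation distance between $\mu$ and $m$. In particular, $\delta(\mu)>0$ means that $\mu$ is not singular. Finally, put
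$$
\Psi(\lambda,\delta)=2(1+\lambda)^2\exp\Big\{\Big(2\sqrt{1+\lambda}+\sqrt{\log(1/\delta)}\Big)^2\Big\},\qquad \lambda\ge0,\quad 0<\delta\le1 .
$$

\section{Densities of Gaussian distributions on compact connected Abelian groups}

For a general convolution semigroup, non-singularity at one moment implies no regularity at later moments. Indeed, let $m_G$ be the Haar distribution of a proper closed subgroup $G$ of $X$. The mixtures $(1-e^{-t})m+e^{-t}m_G$, of the type used in \cite[Lemma 2.5]{F}, form a convolution semigroup. None of them is singular, and none is absolutely continuous. Gaussian semigroups behave differently.

\begin{theorem}\label{th1}
Let $X$ be a compact connected Abelian group, and let $(\gamma_s)$ be a Gaussian semigroup on $X$. Assume that $\delta=\delta(\gamma_t)>0$ for some $t>0$. Then
\begin{equation}\label{count}
N(\lambda)\le\Psi(\lambda t,\delta),\qquad \lambda\ge0 .
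\end{equation}
The distribution $\gamma_s$ has a square integrable density for $s>2t$ and a continuous density for $s>4t$. Moreover, if $s>4t$ and $\beta>s/(s-4t)$, then this density does not exceed $C\delta^{-\beta}$, where $C$ depends only on $s/t$ and $\beta$.
\end{theorem}

We shall derive the theorem from two lemmas on the torus $X=\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, for which $Y=\mathbb Z^n$. By (\ref{par}), $\varphi$ is the restriction to $\mathbb Z^n$ of a positive semidefinite quadratic form. Hence $\varphi(y)=\sum_{i=1}^n\langle v_i,y\rangle^2$ for some $v_i\in\mathbb R^n$. Let $D_i$ be the derivative along $v_i$, and put
$$
\nabla f=(D_1f,\dots,D_nf),\qquad \Delta=\sum_{i=1}^nD_i^2,
$$
$$
P_sf(x)=\int_X f(x+z)\,d\gamma_s(z),\qquad Rf=\int_0^\infty e^{-s}P_sf\,ds .
$$
The operators $\Delta$, $P_s$ and $R$ multiply a character $y$ by $-\varphi(y)$, $e^{-s\varphi(y)}$ and $(1+\varphi(y))^{-1}$ respectively. Both $P_s$ and $R$ are Markov operators preserving $m$. If $f$ is a smooth real function and $\Phi$ is smooth near the range of $f$, then
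\begin{gather}
\frac{d}{ds}P_sf=P_s\Delta f,\qquad \Delta Rf=R\Delta f=Rf-f,\label{a}\\
\Delta\Phi(f)=\Phi'(f)\Delta f+\Phi''(f)|\nabla f|^2,\label{b}\\
|\nabla Rf|\le R|\nabla f|.\label{c}
\end{gather}
The last inequality holds because $R$ commutes with each $D_i$. Denote by $E_\lambda$ the space of real trigonometric polynomials all of whose frequencies $y$ satisfy $\varphi(y)\le\lambda$.

The first lemma constructs the test density, up to normalization.

\begin{lemma}\label{le1}
Let $\lambda\ge0$, $F\in E_\lambda$ and $c>0$. Put $b=4(1+\lambda)$. Then there is a smooth positive function $g$ such that
\begin{equation}\label{g1}
F^2\le 2(1+\lambda)g,\qquad \int g\,dm\le c+(1+\lambda)\|F\|_2^2,
\end{equation}
and for every $q>0$
\begin{equation}\label{g2}
\Delta(g^{-q})\le q(q+1)b\,g^{-q}.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\lambda+\frac12$ and $F_k=(-\Delta/a)^kF$, $k=0,1,\dots$. These functions lie in one finite-dimensional space, and $\|F_k\|_2\le(\lambda/a)^k\|F\|_2$. Therefore the series
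$$
f=c+\sum_{k=0}^\infty F_k^2,\qquad h=\sum_{k=0}^\infty|\nabla F_k|^2
$$
converge uniformly together with all derivatives. Since
$$
\sum_{k=0}^\infty\Big(\frac\lambda a\Big)^{2k}=\frac{(\lambda+\frac12)^2}{\lambda+\frac14}\le1+\lambda,
$$
we have
\begin{equation}\label{intf}
\int f\,dm\le c+(1+\lambda)\|F\|_2^2 .
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{gradf}
|\nabla f|\le2\sum_{k}|F_k|\,|\nabla F_k|\le2\sqrt{fh}.
\end{equation}
Next, $\Delta F_k=-aF_{k+1}$, so (\ref{b}) shows that $\Delta f=2h-2a\sum_kF_kF_{k+1}$. The last sum is at most $\sum_kF_k^2\le f$. Hence
\begin{equation}\label{h}
h\le\tfrac12\Delta f+af .
\end{equation}

Put $g=Rf$. In other words, the Fourier transform of $g$ is the solution of the equation $(1+\varphi(y))\hat g(y)=\hat f(y)$, $y\in Y$. We have $g\ge c$ and $\int g\,dm=\int f\,dm$. Thus the second inequality in (\ref{g1}) follows from (\ref{intf}). Applying $R$ to (\ref{h}) and using (\ref{a}), we find
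$$
Rh\le\tfrac12(g-f)+ag=(1+\lambda)g-\tfrac12f .
$$
By (\ref{c}), (\ref{gradf}) and the Cauchy--Schwarz inequality for the Markov operator $R$,
$$
|\nabla g|^2\le4\big(R\sqrt{fh}\,\big)^2\le4g\,Rh .
$$
Combining the last two estimates, we obtain
\begin{equation}\label{key}
|\nabla g|^2+2fg\le b\,g^2 .
\end{equation}
In particular, $F^2\le f\le bg/2$, which is the first inequality in (\ref{g1}). Finally, (\ref{b}), the equality $\Delta g=g-f$ and (\ref{key}) yield
$$
\frac{\Delta(g^{-q})}{g^{-q}}=q(q+1)\frac{|\nabla g|^2}{g^2}+q\frac fg-q
\le q(q+1)\Big(b-\frac{2f}{g}\Big)+q\frac fg\le q(q+1)b. \qedhere
$$
\end{proof}

By (\ref{g2}), the function $g$ is unlikely to decrease rapidly along the Brownian path. On the other hand, $g$ cannot be much larger than its mean on a set of substantial Haar measure. The second lemma compares these two facts. We write $P_s(x,\cdot)$ for the distribution which represents the functional $f\mapsto P_sf(x)$.

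\begin{lemma}\label{le2}
Let $x$ be a point such that $\delta=\delta(P_1(x,\cdot))>0$. Then
$$
F(x)^2\le\Psi(\lambda,\delta)\,\|F\|_2^2,\qquad F\in E_\lambda,\quad\lambda\ge0 .
$$
\end{lemma}

\begin{proof}
Take $c>0$, and let $b$ and $g$ be as in Lemma \ref{le1}. Fix $q>0$ and put $u(s)=P_s(g^{-q})(x)$. It follows from (\ref{a}) and (\ref{g2}) that $u'\le q(q+1)b\,u$. Therefore
\begin{equation}\label{up}
u(1)\le e^{q(q+1)b}g(x)^{-q}.
\end{equation}
Let $\nu=P_1(x,\cdot)\wedge m$. Jensen's inequality for the distribution $\nu/\delta$ gives
\begin{equation}\label{low}
u(1)\ge\int g^{-q}\,d\nu\ge\delta\Big(\frac1\delta\int g\,d\nu\Big)^{-q}\ge\delta^{1+q}\Big(\int g\,dm\Big)^{-q}.
\end{equation}
From (\ref{up}) and (\ref{low}) we get
$$
g(x)\le\exp\big\{(1+q)b+(1+1/q)\log(1/\delta)\big\}\int g\,dm .
$$
The infimum over $q>0$ of the expression in braces equals $\big(\sqrt b+\sqrt{\log(1/\delta)}\big)^2$. It remains to apply (\ref{g1}) and let $c\to0$.
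\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Replacing $\varphi$ by $t\varphi$, we may assume that $t=1$. Inequality (\ref{count}) is trivial if $N(\lambda)=1$. Otherwise, let $S$ be a finite symmetric subset of $\{y\in Y:\varphi(y)\le\lambda\}$ containing a nonzero element, and let $H$ be the subgroup generated by $S$. Since $Y$ is torsion-free, $H\cong\mathbb Z^n$ for some $n$, and $X/A(X,H)\cong\mathbb T^n$.

The quotient map takes $m$ to the Haar distribution of $\mathbb T^n$. It takes $(\gamma_s)$ to the Gaussian semigroup $(\gamma'_s)$ corresponding to the restriction of $\varphi$ to $H$. The image of $\gamma_1\wedge m$ is dominated by the images of both $\gamma_1$ and $m$, so $\delta(\gamma_1')\ge\delta$. Apply Lemma \ref{le2} on $\mathbb T^n$ to the point $0$ and the function
$$
F(x)=\sum_{y\in S}(x,y).
$$
Since $F(0)=\|F\|_2^2=\mathrm{card}\,S$ and $\Psi$ decreases in $\delta$, we obtain $\mathrm{card}\,S\le\Psi(\lambda,\delta)$. This bound does not involve $n$, and the sets $S$ exhaust $\{y:\varphi(y)\le\lambda\}$. Hence (\ref{count}) holds.

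Let $s>4$ and $\beta>s/(s-4)$. Put $q=1/(\beta-1)$. Then $4(1+q)<s$ and $1+1/q=\beta$. The inequality $(A+B)^2\le(1+q)A^2+(1+1/q)B^2$ and (\ref{count}) give
\begin{equation}\label{sum}
\begin{split}
\sum_{y\in Y}\hat\gamma_s(y)&=s\int_0^\infty e^{-s\lambda}N(\lambda)\,d\lambda\\
&\le 2s\,\delta^{-\beta}\int_0^\infty(1+\lambda)^2e^{4(1+q)(1+\lambda)-s\lambda}\,d\lambda=C\delta^{-\beta},
\end{split}
\end{equation}
where $C<\infty$ depends only on $s$ and $\beta$. So the Fourier series of $\gamma_s$ converges absolutely, and its sum is a continuous density of $\gamma_s$ bounded by $C\delta^{-\beta}$. If $s>2$, then $\sum_y\hat\gamma_s(y)^2=\sum_y\hat\gamma_{2s}(y)<\infty$, and $\gamma_s$ has a square integrable density.
\end{proof}

Theorem \ref{th1} yields a criterion of absolute continuity which is valid for an arbitrary quadratic form $\varphi$.

\begin{corollary}\label{co1}
For a Gaussian semigroup $(\gamma_t)$ on a compact connected Abelian group, conditions $(i)$--$(iv)$ are equivalent:

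$(i)$ no $\gamma_t$ is singular;

$(ii)$ every $\gamma_t$ is absolutely continuous;

$(iii)$ every $\gamma_t$ has a continuous density;

$(iv)$ $\log N(\lambda)=o(\lambda)$ as $\lambda\to\infty$.
\end{corollary}

\begin{proof}
Clearly $(iii)\Rightarrow(ii)\Rightarrow(i)$. If $(i)$ holds, then (\ref{count}) shows that $\limsup_{\lambda\to\infty}\lambda^{-1}\log N(\lambda)\le4t$ for every $t>0$, and $(iv)$ follows. If $(iv)$ holds, then the first integral in (\ref{sum}) converges for every $s>0$, and $(iii)$ follows.
\end{proof}

\section{An extension of Theorem \ref{th1} to nonnegative curvature}

Let $M$ be a compact connected Riemannian manifold of positive dimension whose boundary is empty or smooth and convex. Let $V$ be a smooth function on $M$, and let $m$ be the probability measure proportional to $e^{-V}d\mathrm{vol}$. In this section $\nabla$ is the Riemannian gradient, and
$$
\Delta f=\mathrm{div}\,\nabla f-\langle\nabla V,\nabla f\rangle
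$$
with the Neumann boundary condition. We say that $(M,V)$ is \emph{nonnegatively curved} if $\mathrm{Ric}+\mathrm{Hess}\,V\ge0$. The setting of the Introduction corresponds to $V=0$.

Let $p_t(x,z)$ be the kernel of $P_t=e^{t\Delta}$ with respect to $m$, and define $T_r$ by (\ref{T}). Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-\Delta$, and let $\psi_j$ be the corresponding real orthonormal eigenfunctions. The function $N(\lambda)$ is now replaced by
$$
N_x(\lambda)=\sum_{\lambda_j\le\lambda}\psi_j(x)^2 .
$$

\begin{theorem}\label{th2}
Let $(M,V)$ be nonnegatively curved.

$(i)$ Let $x\in M$, $t>0$ and $\delta=\delta(P_t(x,\cdot))$. Then $N_x(\lambda)\le\Psi(\lambda t,\delta)$ for all $\lambda\ge0$. If $s>4t$ and $\beta>s/(s-4t)$, then
$$
\|p_{s/2}(x,\cdot)\|_2^2=p_s(x,x)\le C\delta^{-\beta},
$$
where $C$ depends only on $s/t$ and $\beta$.

$(ii)$ Inequalities $(\ref{main})$ hold with absolute constants $K$ and $K_1$. In particular,
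$$T_1\le T_2\le T_\infty\le K_1T_1 .$$
\end{theorem}

The curvature enters the proof only through the following known gradient estimates. The second of them will be used in \S4.

\begin{lemma}[{\cite[Chapters 3 and 4]{BGL}; for convex boundary see \cite[Chapter 3]{W}}]\label{le3}
Let $(M,V)$ be nonnegatively curved, and let $s>0$. Then $|\nabla P_sf|\le P_s|\nabla f|$ for every smooth function $f$, and $|\nabla P_sf|\le(2s)^{-1/2}\|f\|_\infty$ for every bounded measurable function $f$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th2}]
Multiplying the metric by a positive constant rescales time and preserves both $m$ and the curvature condition. So we may assume that $t=1$ in $(i)$ and that $T_1=1$ in $(ii)$.

$(i)$ Let $\mathcal A$ be the algebra of smooth real functions on $M$ whose normal derivative vanishes on the boundary. It contains the functions $\psi_j$, lies in the domain of $\Delta$, and is closed under composition with smooth functions. The operators $P_s$ and $R=\int_0^\infty e^{-s}P_s\,ds=(I-\Delta)^{-1}$ are Markov and preserve $m$. By elliptic regularity, $R$ maps $\mathcal A$ into itself. Thus (\ref{a}) and (\ref{b}) hold for $f\in\mathcal A$. Multiplying the first inequality of Lemma \ref{le3} by $e^{-s}$ and integrating, we obtain (\ref{c}). Differentiation under the integral is allowed because $|\nabla P_sf|\le\max|\nabla f|$.

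Let $E_\lambda$ now be the span of the $\psi_j$ with $\lambda_j\le\lambda$. The function $f$ from the proof of Lemma \ref{le1} is then a quadratic polynomial in finitely many $\psi_j$. Hence $F_k$, $f$, $g$ and $g^{-q}$ belong to $\mathcal A$. These are the only functions to which (\ref{a})--(\ref{c}) were applied. Therefore Lemmas \ref{le1} and \ref{le2} hold on $M$ with the same proofs.

Apply Lemma \ref{le2} to $F=\sum_{\lambda_j\le\lambda}\psi_j(x)\psi_j$. Since $F(x)=\|F\|_2^2=N_x(\lambda)$, we get $N_x(\lambda)\le\Psi(\lambda,\delta)$. The bound for
$$
p_s(x,x)=\sum_je^{-s\lambda_j}\psi_j(x)^2=s\int_0^\infty e^{-s\lambda}N_x(\lambda)\,d\lambda
$$
follows as in (\ref{sum}).

$(ii)$ We have $\|p_1(x,\cdot)-1\|_1\le\frac12$, and hence $\delta(P_1(x,\cdot))\ge\frac34$, for every $x$. Evaluating the equality $e^{-\lambda_1t}\psi_1(x)=\int(p_t(x,z)-1)\psi_1(z)\,dm(z)$ at a point where $|\psi_1|$ is maximal, we find
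\begin{equation}\label{gap}
e^{-\lambda_1t}\le\sup_x\|p_t(x,\cdot)-1\|_1,\qquad t>0 .
\end{equation}
In particular, $\lambda_1\ge\log2$. Note that $\log\frac43<1$, $\sqrt{1+\lambda}\le1+\sqrt\lambda$ and $1+\lambda\le e^{\sqrt\lambda}$. So it follows from $(i)$ that
$$
N_x(\lambda)\le2e^9\exp\{4\lambda+6\sqrt\lambda\}.
$$
Take $K>3$ and put $s=4+2K/\sqrt{\lambda_1}$. If $\lambda\ge\lambda_1$, then $s\lambda\ge4\lambda+2K\sqrt\lambda$. Hence
\begin{align*}
p_s(x,x)-1&=s\int_{\lambda_1}^\infty e^{-s\lambda}(N_x(\lambda)-1)\,d\lambda
\le2e^9s\int_0^\infty e^{-(2K-6)\sqrt\lambda}\,d\lambda\\
&\le\frac{4e^9\,(4+2K/\sqrt{\log2})}{(2K-6)^2}.
\end{align*}
Fix an absolute constant $K$ for which the last fraction is at most $\frac14$. Since $p_s(x,x)-1=\|p_{s/2}(x,\cdot)-1\|_2^2$, we obtain $T_2\le s/2$, and then $T_\infty\le2T_2\le s$. This is (\ref{main}) with $K_1=4+2K/\sqrt{\log2}$.
\end{proof}

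We record two consequences. The first is the case of flat tori, stated in the language of lattices. It shows that the smoothing parameter $\eta_{1/2}(L)$ of Micciancio and Regev \cite{MR} coincides with its total variation analogue up to an absolute factor.

\begin{corollary}\label{co2}
Let $L$ be a lattice of full rank in $\mathbb R^n$, let $L^*$ be the dual lattice, and let $\sigma>0$. Assume that the distribution with the density $\sigma^{-n}e^{-\pi|x|^2/\sigma^2}$, reduced modulo $L$, is within total variation distance $\frac14$ of the uniform distribution. Then
$$
\sum_{y\in L^*\setminus\{0\}}e^{-\pi K_1\sigma^2|y|^2}\le\frac12 .
$$
\end{corollary}

\begin{proof}
Put $M=\mathbb R^n/L$ and $t=\sigma^2/(4\pi)$. The assumption means that $T_1\le t$, so $T_\infty\le K_1t$. The sum in question equals $p_{K_1t}(0,0)-1$.
\end{proof}

The second consequence removes commutativity from Theorem \ref{th1}. Let $G$ be a compact connected group. A convolution semigroup on $G$ is a \emph{symmetric central Gaussian semigroup} if its image on each Lie quotient of $G$ is generated by an operator $\sum_iD_i^2$, where the $D_i$ are left-invariant vector fields and the tensor $\sum_iD_i\otimes D_i$ is $\mathrm{Ad}$-invariant (see \cite{BS}).

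\begin{proposition}\label{pr1}
Let $(\gamma_s)$ be a symmetric central Gaussian semigroup on a compact connected group $G$. If $\gamma_t$ is not singular, then $\gamma_s$ has a square integrable density for $s>2t$ and a continuous density for $s>4t$. In particular, if all $\gamma_s$ are absolutely continuous, then all of them have continuous densities.
\end{proposition}

\begin{proof}
Put $\delta=\delta(\gamma_t)>0$. Take finitely many pairwise inequivalent irreducible unitary representations of $G$, not all trivial. Let $G'$ be the quotient of $G$ by their common kernel. It is a compact connected Lie group, and the image $\gamma'_t$ of $\gamma_t$ satisfies $\delta(\gamma'_t)\ge\delta$.

The span of the corresponding fields $D_i$ is an ideal of the Lie algebra of $G'$, and $\gamma'_t$ is concentrated on the connected Lie subgroup generated by this ideal. A Lie subgroup of smaller dimension has Haar measure zero. Hence the $D_i$ span the whole Lie algebra, and $\sum_iD_i^2$ is the Laplacian of a bi-invariant metric. Such a metric has nonnegative Ricci curvature.

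On the matrix coefficients of an irreducible representation $\pi$ the Laplacian acts as a scalar $-\lambda_\pi$. Thus $\int\pi\,d\gamma_s=e^{-s\lambda_\pi}I$. Let $d_\pi$ and $\chi_\pi$ be the dimension and the character of $\pi$. For $s>4t$, Theorem \ref{th2}$(i)$ gives
$$
\sum_{\pi}d_\pi^2e^{-s\lambda_\pi}\le C\delta^{-\beta},
$$
where the sum is over the irreducible representations of $G'$. The right-hand side does not depend on $G'$, so the same bound holds for the sum over all irreducible representations of $G$. Therefore the series $\sum_\pi d_\pi e^{-s\lambda_\pi}\overline{\chi_\pi}$ converges uniformly, and its sum is the density of $\gamma_s$. By the Plancherel theorem, $\gamma_{s/2}$ has a square integrable density.
\end{proof}

\section{Theorem A fails without the product structure}

In the situation of Theorem A, absolute continuity of $\gamma_1$ implies that $\gamma_1$ has a square integrable density and that $\gamma_2$ has a continuous one. Both implications are false for general Gaussian semigroups on the same group.

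\begin{theorem}\label{th3}
There is a Gaussian semigroup $(\gamma_s)$ on $\mathbb T^\infty$ such that $\gamma_1$ is absolutely continuous, whereas $\gamma_s$ has no square integrable density for $s<e/2$ and no bounded density for $s<e$.
\end{theorem}

The example is an infinite product of tori defined by random lattices. The gap between smoothing in total variation and in the uniform norm for such lattices is known in coding theory (see \cite{DDRT,LLB}). We include the computation, which rests on a consequence of Siegel's mean value theorem.

\begin{lemma}[{\cite{Si}}]\label{le4}
Let $n\ge2$ and $v>0$, and let $\psi$ be a nonnegative continuous integrable function on $\mathbb R^n$. Then there is a lattice $L$ of covolume $v$ such that $\sum_{u\in L\setminus\{0\}}\psi(u)\le v^{-1}\int\psi\,dx$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $j\ge2$ be an integer. Put $n=j^4$ and $v=(4\pi e^{1-2/j})^{n/2}$. Let $k(x)$ be equal to $(4\pi)^{-n/2}e^{-|x|^2/4}$ if $|x|^2\ge2n(1-1/j)$ and to $0$ otherwise. Put $\kappa=\int k\,dx$. Chebyshev's inequality for the $\chi^2$ distribution gives $1-\kappa\le2j^2/n=2j^{-2}$. We also have $v\sup k\le e^{-j^3/2}$.

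Apply Lemma \ref{le4} to $\psi=k*k$, and denote the resulting lattice by $L_j$. On the torus $X_j=\mathbb R^n/L_j$ consider the function $\rho(x)=v\sum_{u\in L_j}k(x+u)$. Then $\int\rho\,dm=\kappa$ and, since $k$ is even,
$$
\int\rho^2dm=v\sum_{u\in L_j}(k*k)(u)\le v\int k^2dx+\kappa^2\le e^{-j^3/2}+\kappa^2 .
$$
Hence $\|\rho-\kappa\|_1\le e^{-j^3/4}$. Let
$$
p^{(j)}_s(x)=v(4\pi s)^{-n/2}\sum_{u\in L_j}e^{-|x+u|^2/(4s)}
$$
be the heat kernel of $X_j$. The function $p_1^{(j)}-\rho$ is nonnegative and has the integral $1-\kappa$. Therefore
\begin{equation}\label{tv}
\|p^{(j)}_1-1\|_1\le4j^{-2}+e^{-j^3/4}.
\end{equation}
On the other hand, for every $s<e$
\begin{equation}\label{blow}
\|p^{(j)}_{s/2}\|_2^2=p^{(j)}_s(0)\ge\big(e^{1-2/j}/s\big)^{n/2}\longrightarrow\infty,\qquad j\to\infty .
\end{equation}

Let $X$ be the product of the groups $X_j$, $j\ge2$. Then $X\cong\mathbb T^\infty$, and $Y$ is the weak direct product of the lattices $L_j^*$. Consider the Gaussian semigroup corresponding to $\varphi(y)=4\pi^2\sum_j|y_j|^2$. Each $\gamma_s$ is the product of the distributions with the densities $p_s^{(j)}$. The right-hand sides of (\ref{tv}) are summable. Hence the partial products of the functions $p_1^{(j)}$ converge in $L^1(m)$, and their limit is a density of $\gamma_1$. Passing to a marginal increases neither the $L^2$ norm nor the $L^\infty$ norm of a density, so the remaining assertions follow from (\ref{blow}).
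\end{proof}

Theorems \ref{th1} and \ref{th3} place the best constant for continuous densities on Abelian groups between $e$ and $4$. For manifolds no gap remains, even if weights and boundaries are excluded.

\begin{proposition}\label{pr2}
There is a sequence of closed manifolds of nonnegative sectional curvature, with $V=0$, along which
$$
\lambda_1T_1\to\infty,\qquad T_2/T_1\to2,\qquad T_\infty/T_1\to4 .
$$
\end{proposition}

\begin{proof}
Let $l$ be a large integer, and put $n=l^3$. All limits below are taken as $l\to\infty$. Let $w$ be the convolution of the concave function
$$
\min\Big\{x,\ \frac12\Big(1-\frac{2x}{n}\Big),\ l+1-x\Big\}
$$
with a smooth even probability density supported in $[-\frac14,\frac14]$. Then $w$ is concave and $|w'|\le1$. Moreover, $w(x)=x$ near $0$, $w(x)=l+1-x$ near $l+1$, and $w(x)=\frac12(1-2x/n)$ on $[1,l]$. So the formula $dx^2+w(x)^2g_{S^n}$, $0\le x\le l+1$, where $g_{S^n}$ is the round metric, defines a smooth metric on $M=S^{n+1}$. Its sectional curvatures lie between $-w''/w$ and $(1-w'^2)/w^2$, and hence are nonnegative.

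1. We bound $T_\infty$ from below. Under $m$ the coordinate $x$ has a density proportional to $w^n$, and $w(x)^n=2^{-n}e^{-2x}(1+o(1))$ uniformly on $[1,l]$. Put $J=\{l-\sqrt l\le x\le l\}$. Comparing $J$ with the set $\{1\le x\le2\}$, we see that $m(J)\le e^{-2l+o(l)}$. Let $F=e^x\sin\big(\pi(l-x)/\sqrt l\big)$ on $J$ and $F=0$ elsewhere. Then $\int|\nabla F|^2dm=(1+o(1))\|F\|_2^2$. By the spectral theorem and Jensen's inequality, for every $s>0$
$$
e^{-(1+o(1))s}\|F\|_2^2\le\int F\,P_sF\,dm\le\|F\|_1^2\,\sup p_s\le m(J)\,\|F\|_2^2\,\sup p_s .
$$
For $s=T_\infty$ we have $\sup p_s\le\frac32$. Hence
\begin{equation}\label{Tinf}
2T_2\ge T_\infty\ge(2-o(1))\,l .
\end{equation}

2. We bound $T_1$ from above. Fix $\varepsilon>0$ and put $t=(\frac12+\varepsilon)l$. The $x$-coordinate $Z$ of the diffusion generated by $\Delta$ satisfies
$$
dZ_u=\sqrt2\,dW_u+n\frac{w'(Z_u)}{w(Z_u)}\,du,
$$
where $W$ is a standard Wiener process. Since $\log w$ is concave, the drift is at most $-2$ whenever $Z_u\ge1$.

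Assume that $Z_t>1+\log l$. If $Z_u>1$ for all $u\le t$, then $\sqrt2\,W_t>2t-l=2\varepsilon l$. The probability of the latter event tends to zero. Otherwise, considering the last visit of $Z$ to $1$ before the time $t$, we find
$$
\sup_{0\le u\le t}\big(\sqrt2\,(W_t-W_{t-u})-2u\big)>\log l .
$$
This event has probability at most $e^{-2\log l}$. Thus for the set $B=\{x\le1+\log l\}$ we have $P_t(z,B)\to1$ uniformly in $z\in M$.

The diameter of $B$ is at most $2(1+\log l)$. If $|f|\le1$, then by Lemma \ref{le3} the function $P_{\varepsilon l}f$ is Lipschitz with the constant $(2\varepsilon l)^{-1/2}$. So its oscillation on $B$ tends to zero. Consequently, the oscillation of $P_{t+\varepsilon l}f$ on $M$ tends to zero uniformly in $f$, and therefore
$$
\sup_z\|p_{t+\varepsilon l}(z,\cdot)-1\|_1\to0 .
$$
By (\ref{gap}), this implies that $\lambda_1l\to\infty$. Since $\varepsilon$ is arbitrary, it also implies that $T_1\le(\frac12+o(1))\,l$.

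Together with (\ref{Tinf}), the last estimate gives $\liminf T_2/T_1\ge2$ and $\liminf T_\infty/T_1\ge4$. Furthermore, $T_1\ge T_\infty/K_1\ge l/K_1$ for large $l$, so $\lambda_1T_1\to\infty$. The matching upper limits now follow from (\ref{main}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Ben} A. Bendikov, \emph{Potential Theory on Infinite-Dimensional Abelian Groups}, de Gruyter, 1995.

\bibitem{BS} A. Bendikov, L. Saloff-Coste, Central Gaussian semigroups of measures with continuous density, J. Funct. Anal. 186 (2001), 206--268.

\bibitem{Berg} C. Berg, Potential theory on the infinite dimensional torus, Invent. Math. 32 (1976), 49--100.

\bibitem{DR} D. Dadush, O. Regev, Towards strong reverse Minkowski-type inequalities for lattices, Proc. 57th IEEE Symposium on Foundations of Computer Science (2016), 447--456.

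\bibitem{DDRT} T. Debris-Alazard, L. Ducas, N. Resch, J.-P. Tillich, Smoothing codes and lattices: systematic study and new bounds, IEEE Trans. Inform. Theory 69 (2023).

\bibitem{F} G. Feldman, The Heyde characterization theorem on compact totally disconnected and connected Abelian groups, J. Fourier Anal. Appl. 27 (2021).

\bibitem{LLB} L. Luzzi, C. Ling, M. R. Bloch, Optimal rate-limited secret key generation from Gaussian sources using lattices, IEEE Trans. Inform. Theory 69 (2023).

\bibitem{MR} D. Micciancio, O. Regev, Worst-case to average-case reductions based on Gaussian measures, SIAM J. Comput. 37 (2007), 267--302.

\bibitem{Pa} K. R. Parthasarathy, \emph{Probability Measures on Metric Spaces}, Academic Press, 1967.

\bibitem{RS} O. Regev, N. Stephens-Davidowitz, A reverse Minkowski theorem, Ann. of Math. 199 (2024), 1--49.

\bibitem{Sa} J. Salez, Cutoff for non-negatively curved diffusion processes, preprint, 2025.

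\bibitem{SC} L. Saloff-Coste, Analysis on compact Lie groups of large dimension and on connected compact groups, Colloq. Math. 118 (2010), 183--199.

\bibitem{Si} C. L. Siegel, A mean value theorem in geometry of numbers, Ann. of Math. 46 (1945), 340--347.

\bibitem{W} F.-Y. Wang, \emph{Analysis for Diffusion Processes on Riemannian Manifolds}, World Scientific, 2014.

\end{thebibliography}

\end{document}
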